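\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\operatorname{div}}

\begin{document}

\title{Axisymmetric flows around a strong vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity for a class of large axisymmetric solutions with swirl of the Navier--Stokes equations in $\R^3$. For every set $\mathcal K$ of axisymmetric data which is bounded in $H^1$ and precompact in $L^2$, there is one purely swirling Schwartz field $W$ such that all the data $W+w_0$, $w_0\in\mathcal K$, generate global smooth solutions. No component of $w_0$ is assumed small. The main step is a global regularity theorem for arbitrarily large axisymmetric perturbations of a strong columnar vortex, which includes the Lamb--Oseen vortex.
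\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the Navier--Stokes equations
\begin{equation*}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \D u=0\qquad\text{in }\R^3\times(1,\infty). \tag{1.1}
\end{equation*}
We prescribe the data at $t=1$, since the vortices used below are self-similar about $t=0$. A solenoidal datum in $H^1$ generates a unique \emph{strong solution}, that is, a solution in $C([1,T];H^1)\cap L^2(1,T;H^2)$ for some $T>1$. It is smooth for $t>1$, and it is called global if $T$ can be taken arbitrarily large.

In cylindrical coordinates $(r,\theta,z)$, a vector field
\[
u=u^re_r+u^\theta e_\theta+u^ze_z
\]
is axisymmetric if its three components do not depend on $\theta$. The component $u^\theta$ is the swirl. Axisymmetric solutions without swirl are global \cite{La}, \cite{UY}. With swirl, $ru^\theta$ obeys a maximum principle \cite{CL}, which gives a scale-invariant bound, but global regularity is an open problem. Type I singularities are excluded in \cite{CSTY}, \cite{KNSS}. Regularity under a condition $|ru^\theta|\le c|\log r|^{-k}$ near the axis is proved for $k=2$ in \cite{LZ}, for $k=3/2$ in \cite{Wei} and for $k=5/4$ in \cite{Pal}.

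Abe and Seregin \cite{AS} constructed global solutions for large data with bounded $ru^\theta$ outside a cylinder, as approximations of flows in $\R^3$. There the obstacle keeps the fluid away from the axis. In $\R^3$ itself, global solutions with swirl are known when the swirl is small compared with the rest of the data \cite{LZ}, \cite{Wei}, \cite{LiuZ}, \cite{Pal}, or when the data are strongly anisotropic \cite{HLL}, \cite{CG}.

Our aim is to show that a strong vortex on the axis can take the place of the obstacle, and that this vortex can have finite energy.

\begin{thm}
Let $\mathcal K$ be a set of axisymmetric solenoidal vector fields which is bounded in $H^1(\R^3)$ and precompact in $L^2(\R^3)$. Then, there exists an axisymmetric Schwartz field $W=W^\theta e_\theta$ such that, for every $w_0\in\mathcal K$, the strong solution of (1.1) with $u(1)=W+w_0$ is global.
\end{thm}

For example, $\mathcal K$ may consist of all axisymmetric solenoidal fields supported in a given ball whose $H^1$-norms are below a given number.

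We obtain $W$ by cutting off a columnar vortex. For a positive measure $\mu$ on $[0,\infty)$, we set
\begin{equation*}
V_\mu=\frac{\Gamma_\mu}{r}e_\theta,\qquad \Gamma_\mu(r,t)=\int\Big(1-e^{-r^2/4(t+s)}\Big)\dd\mu(s). \tag{1.2}
\end{equation*}
The field $V_\mu$ solves the heat equation and $V_\mu\cdot\nabla V_\mu$ is a gradient, so $V_\mu$ solves (1.1). We use the measures
\[
\mu_0=\delta_0,\qquad \mu_\alpha=\alpha s^{\alpha-1}\dd s\quad (0<\alpha<1/2),
\]
and write $V^\alpha=V_{\mu_\alpha}$. The field $V^0$ is the Lamb--Oseen vortex. Each $V^\alpha$ is self-similar and decays like $r^{2\alpha-1}$ as $r\to\infty$.

\begin{thm}
Let $0\le\alpha<1/2$ and $R>0$. There exists $M_0=M_0(\alpha,R)$ such that the following holds for $M\ge M_0$. Let $w_0\in H^1$ be axisymmetric and solenoidal with
\[
\|w_0\|_2+\|\partial_zw_0\|_2\le R.
\]
If $\alpha=0$, assume also that $\|e^{r^2/8}w_0^\theta\|_2+\|e^{r^2/8}\partial_zw_0^\theta\|_2\le R$. Then, (1.1) has a unique solution $u=MV^\alpha+w$ with $w(1)=w_0$ and $w\in C([1,T];H^1)\cap L^2(1,T;H^2)$ for all $T>1$. Moreover,
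\begin{equation*}
\sup_{t\ge1}\|w(t)\|_2^2+\int_1^\infty\|\nabla w\|_2^2\,\dd t\le CR^2 \tag{1.3}
\end{equation*}
with a constant $C$ depending only on $\alpha$.
\end{thm}

\begin{rems}
(i) The regularity problem itself is not settled here. The field $W$ is large and depends on $\mathcal K$, and our proof gives no explicit value of $M_0$. For a single datum one could simply cancel the swirl; the point of Theorem 1.1 is that the same $W$ works for all of $\mathcal K$. A large field is added to the data also in \cite{CGZ}, but there the original datum must already generate a global solution.

\noindent
(ii) The closest earlier results concern fast rigid rotation, which gives global regularity for large perturbations without any symmetry \cite{BMN}, \cite{CDGG}. We follow the scheme of \cite{CDGG}: an energy estimate in which rotation cancels, a dispersive estimate, and a perturbation argument. The background flow in those works grows linearly in $r$ and enters only through the constant Coriolis operator. Our background flows decay in $r$ and evolve in time, and the waves they carry are trapped near the axis. For $\alpha=0$ the function $rV^\theta$ is bounded. The boundedness of the circulation is what eventually allows a cut-off to finite energy.

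\noindent
(iii) For the Lamb--Oseen vortex, global solutions are constructed in \cite{BGH} for general three-dimensional perturbations which are small in terms of the circulation. Large helical perturbations are treated in \cite{Vila}; in that class a two-dimensional Ladyzhenskaya inequality is available. See \cite{GS}, \cite{MRZ} for the linearized Euler equations near columnar vortices.

\noindent
(iv) The function $rW^\theta$ is bounded. Hence $W+w_0$ satisfies the conditions imposed in \cite{AS}, now in the whole space, whenever $rw_0^\theta\in L^\infty$. Since the set of data with global solutions is open in $\dot H^{1/2}$ \cite{GIP}, small non-axisymmetric perturbations of $W+w_0$ are also allowed.
\end{rems}

We outline the proofs. Let $F$ and $\zeta$ be the angular velocity and the vorticity of the vortex. The linear terms of size $M$ are skew-symmetric for the energy
\[
\int_{\R^3}\Big(|w^r|^2+|w^z|^2+\frac{2F}{\zeta}|w^\theta|^2\Big)\dd x .
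\]
This classical weight is tied to Rayleigh's criterion and comes from the energy--Casimir method \cite{SH}. Functionals of this kind have been used with viscosity for Couette flow \cite{JH}, \cite{YWR} and for planar vortices \cite{GSv}. We show that viscosity dissipates this energy for the superpositions (1.2) that we need, with constants independent of $M$.

The skew-symmetric part generates Kelvin waves \cite{Kelvin}. They do not escape radially, but they disperse along the axis. We prove that the linearized solution tends to zero in $L^2_tL^3_x$ as $M\to\infty$ if its vertical frequencies stay away from zero and infinity. For axisymmetric fields this is enough to make its self-interaction small, and Theorem 1.2 follows.

For Theorem 1.1 we modify $MV^{1/10}$ at three widely separated scales. We first stop the growth of the circulation. This amplifies the perturbation only by a small power of the scale, which diffusion has already gained. Much farther out we bring the circulation back to zero. This region is centrifugally unstable, but its total amplification does not depend on its radius. Finally we cut off slowly in $z$, as in \cite{CG}.

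Section 2 collects standard facts on the perturbed equations. The weighted energy estimate is proved in Section 3 and the dispersive estimate in Section 4. Sections 5 and 6 contain the proofs of Theorems 1.2 and 1.1. Some interpolation inequalities are given in Appendix A.

\section{Perturbations of a swirling flow}

From now on, all vector fields are axisymmetric. For a field $w$, we write $v=w^re_r+w^ze_z$ for its meridional part. We recall that
\begin{equation*}
|\nabla w|^2=|\nabla w^r|^2+|\nabla w^\theta|^2+|\nabla w^z|^2+\frac{|w^r|^2+|w^\theta|^2}{r^2}. \tag{2.1}
\end{equation*}
We use the anisotropic spaces
\[
X=L^2(\R^2;H^{3/4}(\R)),\qquad Z=L^4(\R^2;H^{3/4}(\R)),
\]
where $H^{3/4}$ refers to the variable $z$. Thus $\|f\|_X=\|Jf\|_2$ for $J=(1-\partial_z^2)^{3/8}$. The \emph{vertical spectrum} of a function is the support of its Fourier transform in $z$. Constants $C$ may depend on $\alpha$, but not on $M$, unless we say so.

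For $U=rF(r,z,t)e_\theta$ and $\zeta=2F+r\partial_rF$, we have
\begin{equation*}
U\cdot\nabla w+w\cdot\nabla U=-2Fw^\theta e_r+(\zeta w^r+r\partial_zF\,w^z)e_\theta=:Kw. \tag{2.2}
\end{equation*}
So $K$ is multiplication by a matrix, and perturbations of $U$ satisfy equations of the form
\begin{equation*}
\partial_tw-\Delta w+Kw+w\cdot\nabla w+\nabla p=f,\qquad\D w=0. \tag{2.3}
\end{equation*}
For $U=V_\mu$, we have $f=0$, $F=\Gamma_\mu/r^2$ and $\zeta=\partial_r\Gamma_\mu/r$, and we write $K=K_\mu$. Then $K_\mu(t)=\int K^0(t+s)\dd\mu(s)$, where $K^0=K_{\delta_0}$ satisfies
\begin{equation*}
|K^0|\le\frac{C}{t+r^2},\qquad|\partial_tK^0|\le\frac{C}{t^2}. \tag{2.4}
\end{equation*}
Since $K_\mu$ acts only on $w^r$ and $w^\theta$, (2.1) and (2.4) give
\begin{equation*}
|K_{\mu_\alpha}|\le C(t+r^2)^{\alpha-1},\qquad|K_{\mu_\alpha}w|\le Ct^{\alpha-\frac12}|\nabla w|. \tag{2.5}
\end{equation*}

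\begin{lem}
Let $K$ be a bounded matrix of the form (2.2), let $f\in L^2_{\rm loc}([1,\infty);L^2)$, and let $w_0\in H^1$ be solenoidal. Then, (2.3) has a unique strong solution with $w(1)=w_0$. It is axisymmetric, it exists as long as $\|\nabla w\|_2$ stays bounded, and
\begin{equation*}
\frac{\dd}{\dd t}\|\nabla w\|_2^2+\|\Delta w\|_2^2\le C\min\{\|\nabla w\|_2^4,\|w\|_Z^4\}\|\nabla w\|_2^2+C\|Kw-f\|_2^2. \tag{2.6}
\end{equation*}
\end{lem}

\begin{proof}
The construction for $K=0$ \cite[Chapter 6]{RRS} is unaffected by a bounded term of order zero. Axial symmetry follows from uniqueness. We test (2.3) with $-\Delta w$ and use either of the bounds
\[
\|w\cdot\nabla w\|_2\le\|w\|_6\|\nabla w\|_3,\qquad
\|w\cdot\nabla w\|_2\le\|w\|_{L^4(\R^2;L^\infty)}\|\nabla w\|_{L^4(\R^2;L^2)}.
\]
By Sobolev's inequality and (A.1), both $\|\nabla w\|_3$ and $\|\nabla w\|_{L^4(\R^2;L^2)}$ are bounded by $C\|\nabla w\|_2^{1/2}\|\Delta w\|_2^{1/2}$. Young's inequality yields (2.6).
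\end{proof}

\begin{prop}
Let $\bar w$ be a strong solution on $[1,T]$ of (2.3) with a matrix $\bar K$ and zero force. Assume that $\|\bar w\|_{L^\infty(1,T;H^1)}$, $\|\bar K\|_\infty$ and $\|K\|_\infty$ are at most $A$.

\noindent
(i) Among such solutions, the map $\bar w(1)\mapsto\bar w$ is Lipschitz from $L^2$ to $C([1,T];L^2)$.

\noindent
(ii) For $\varepsilon>0$ there is $\delta=\delta(A,T,\varepsilon)>0$ with the following property. If $h=f+(\bar K-K)\bar w$ satisfies $\|h\|_{L^2(1,T;L^2)}\le\delta$, then the strong solution of (2.3) with $w(1)=\bar w(1)$ exists on $[1,T]$ and $\|w-\bar w\|_{L^\infty(1,T;H^1)}\le\varepsilon$.
\end{prop}

\begin{proof}
In (i), the difference $d$ of two solutions satisfies $\frac{\dd}{\dd t}\|d\|_2^2\le C(A)\|d\|_2^2$. In (ii), $d=w-\bar w$ satisfies
\[
\partial_td-\Delta d+Kd+\bar w\cdot\nabla d+d\cdot\nabla\bar w+d\cdot\nabla d+\nabla q=h,\qquad d(1)=0.
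\]
Since $\|\bar w\cdot\nabla d+d\cdot\nabla\bar w\|_2\le CA\|\nabla d\|_2^{1/2}\|\Delta d\|_2^{1/2}$, we obtain
\[
\frac{\dd}{\dd t}\|d\|_{H^1}^2\le C(A)\|d\|_{H^1}^2+C\|d\|_{H^1}^6+C\|h\|_2^2 .
\]
Both assertions follow from Gronwall's inequality.
\end{proof}

\section{A weighted energy estimate}

\subsection{The linear estimate}
Let $c_0=1/74$, and let $|\mu|$ denote the total mass of $\mu$. We call a pair $(\mu,S)$ \emph{admissible} in the following two cases, where $M>0$:
\begin{itemize}
\item[(a)] $\mu=M\mu_\alpha$ with $0<\alpha<1/2$, and $S=\alpha^{-1/2}$;
\item[(b)] $\mu=M\delta_0$, or $\mu$ is the restriction of a measure in (a) to an interval $[0,a]$ with $0<a<\infty$, and $1+2|\mu|/c_0\le S<\infty$.
\end{itemize}
With $F$ and $\zeta$ as in Section 2, we set
\[
\rho=\frac{2F}{\zeta},\qquad\sigma=\min\{\sqrt\rho,S\}.
\]
We shall see that $\sigma\ge1$, and that $\sigma=\sqrt\rho$ in the case (a). The function $\sigma$ is Lipschitz in $(r,t)$ on bounded time intervals. Indeed, in (a) the functions $F$ and $\zeta$ are comparable to $(t+r^2)^{\alpha-1}$ and their derivatives obey the same upper bound, while in (b) we have $\sigma=S$ for large $r$.

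To a field $w=v+w^\theta e_\theta$ we associate
\[
g=\sigma w^\theta,\qquad Y=v+ge_\theta,\qquad DY=\Big(\nabla Y,\ \frac{\partial_r\sigma}{\sigma}g\Big),
\]
and we set $\langle h,w\rangle_\sigma=\int(h^rw^r+h^zw^z+\sigma^2h^\theta w^\theta)\,\dd x$. Observe that
\begin{equation*}
|w|\le|Y|\le S|w|,\qquad|\nabla w|^2\le2|DY|^2. \tag{3.1}
\end{equation*}

\begin{lem}
Let $(\mu,S)$ be admissible and let $0\le\chi(z,t)\le1$. Then, strong solutions of
\[
\partial_tw-\Delta w+\chi K_\mu w+\nabla p=h,\qquad\D w=0,
\]
satisfy
\begin{equation*}
\frac{\dd}{\dd t}\|Y\|_2^2+c_0\|DY\|_2^2\le2\langle h,w\rangle_\sigma. \tag{3.2}
\end{equation*}
\end{lem}

The lemma rests on a pointwise inequality for the weight.

\begin{prop}
We have $\rho\ge1$, and $\rho\le1/\alpha$ in the case (a). The function $\ell=\log\sqrt\rho$ satisfies
\begin{equation*}
1-r^2(\partial_r\ell)^2-r^2\partial_t\ell\ge c_0\big(1+r^2(\partial_r\ell)^2\big). \tag{3.3}
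\end{equation*}
\end{prop}

\begin{proof}
We set $y=r^2/4$, $\eta=y/t$ and $\xi=y/(t+s)\le\eta$. Then $F=\Gamma_\mu/4y$, $\zeta=\partial_y\Gamma_\mu/2$ and
\[
\rho=\frac{\Gamma_\mu}{y\partial_y\Gamma_\mu}=\frac{\int(1-e^{-\xi})\dd\mu}{\int\xi e^{-\xi}\dd\mu}.
\]
Hence $1\le\rho\le e^\eta$, and $q=1-1/\rho$ satisfies $0\le q\le\min\{1,\eta\}$. In the case (a), $\Gamma_\mu$ is homogeneous of degree $\alpha$ in $(y,t)$ and decreasing in $t$. Thus $y\partial_y\Gamma_\mu\ge\alpha\Gamma_\mu$, that is, $\rho\le1/\alpha$.

Let $\mathbb E$ be the mean for the probability measure proportional to $\xi e^{-\xi}\dd\mu(s)$, and let $m_j=\mathbb E\,\xi^j$. Since $y\partial_y\xi=\xi$ and $y\partial_t\xi=-\xi^2$, we find
\begin{align*}
y\partial_y\log\zeta&=-m_1, & y\partial_t\log\zeta&=m_2-m_1,\\
y\partial_y\log F&=-q, & y\partial_t\log F&=-m_1(1-q).
\end{align*}
Therefore $r\partial_r\ell=m_1-q$ and $r^2\partial_t\ell=2(m_1q-m_2)$. As $m_2\ge m_1^2$, the left-hand side of (3.3) is
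\begin{equation*}
1+2m_2-m_1^2-q^2\ge1+m_1^2-q^2. \tag{3.4}
\end{equation*}

We claim that
\begin{equation*}
m_1\ge\frac{(1-\alpha)\eta}{1+\eta}. \tag{3.5}
\end{equation*}
For $\mu=M\delta_0$, we have $m_1=\eta$. In the other cases, the integral of $\partial_s(s^\alpha\xi e^{-\xi})$ over the support of $\mu$ is non-negative. This means that
\[
\alpha+\mathbb E\Big[\frac{s}{t+s}(\xi-1)\Big]\ge0 .
\]
Since $s/(t+s)=1-\xi/\eta\in[0,1]$, it follows that $\alpha+m_1-1+m_1/\eta\ge0$, which is (3.5).

If $\eta\le1/2$, then $1-q^2\ge3/4$. If $\eta\ge1/2$, then $m_1\ge1/6$. In both cases the right-hand side of (3.4) is at least $(1+m_1^2)/37$. Since $(m_1-q)^2\le1+m_1^2$, we obtain (3.3).
\end{proof}

\begin{proof}[Proof of Lemma 3.1]
The pressure is axisymmetric, so $\langle\nabla p,w\rangle_\sigma=0$. Integration by parts gives
\[
\langle\partial_tw-\Delta w,w\rangle_\sigma=\frac12\frac{\dd}{\dd t}\|Y\|_2^2+\|\nabla v\|_2^2+\|\nabla g\|_2^2
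+\int\Big(\frac1{r^2}-\frac{(\partial_r\sigma)^2}{\sigma^2}-\frac{\partial_t\sigma}{\sigma}\Big)g^2\,\dd x .
\]
We apply (3.3) where $\sigma<S$. Elsewhere, the derivatives of $\sigma$ vanish almost everywhere. Thus the last three terms add up to at least $c_0\|DY\|_2^2$. Next,
\[
\langle\chi K_\mu w,w\rangle_\sigma=\int\chi(\sigma^2\zeta-2F)w^rw^\theta\,\dd x .
\]
The integrand vanishes unless $\sigma=S<\sqrt\rho$, which occurs only in the case (b). On that set $0\le2F-\sigma^2\zeta\le2|\mu|/r^2$ and $w^\theta=g/S$. By (2.1), the modulus of the integral is at most $(|\mu|/S)\|\nabla Y\|_2^2\le(c_0/2)\|DY\|_2^2$. This proves (3.2).
\end{proof}

\subsection{The nonlinear terms}
For solenoidal fields $w_1,w_2,w_3$, with associated fields $Y_1,Y_2,Y_3$, we set
\[
B(w_1,w_2,w_3)=\langle w_1\cdot\nabla w_2,w_3\rangle_\sigma .
\]

\begin{prop}
The estimates
\begin{align*}
|B(w,w,w)|&\le C\|w\|_3\|DY\|_2^2, \tag{3.6}\\
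|B(w_1,w_2,J^2w_3)|&\le C\|Y_1\|_Z\|Y_2\|_Z\|DY_3\|_X, \tag{3.7}\\
|B(w,w,w_3)|&\le C\|Y\|_3\|\partial_zY\|_2\|DY_3\|_2 \tag{3.8}
\end{align*}
hold with an absolute constant $C$.
\end{prop}

\begin{proof}
We write $w_1\cdot\nabla w_2$ in cylindrical coordinates and integrate by parts to get
\begin{equation*}
\begin{aligned}
B(w_1,w_2,w_3)=&-\int\Big(v_2\cdot(v_1\cdot\nabla v_3)+g_2\,v_1\cdot\nabla g_3+\frac{\partial_r\sigma}{\sigma}w_1^rg_2g_3\Big)\dd x\\
&+\int\Big(g_1w_2^r\frac{g_3}{r}-\frac{g_1g_2}{\sigma^2}\frac{w_3^r}{r}\Big)\dd x .
\end{aligned} \tag{3.9}
\end{equation*}
If the three fields coincide, the first two terms integrate to zero. The others are bounded by $C\|w^r\|_3\|g\|_6\|DY\|_2$, which gives (3.6).

Each term of (3.9) is a product of a component of $Y_1$, a component of $Y_2$, a component of $DY_3$ and a factor independent of $z$ with modulus at most one. Since $H^{3/4}(\R)$ is an algebra, (3.7) follows from H\"older's inequality in $\R^2$.

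For (3.8), we set $w_1=w_2=w$ and divide the terms into three groups. The terms containing a factor $w^r$ from $v_1\cdot\nabla$, $w_1^r$ or $w_2^r$ are bounded by $C\|w^r\|_6\|Y\|_3\|DY_3\|_2$. The planar field $w^re_r$ is curl-free and has divergence $-\partial_zw^z$. Hence
\[
\|w^r\|_6\le C\|\nabla(w^re_r)\|_2=C\|\partial_zv\|_2 .
\]
The terms coming from $w^z\partial_z$ add up to $\int\partial_z(w^zY)\cdot Y_3\,\dd x$, which is bounded by $2\|Y\|_3\|\partial_zY\|_2\|Y_3\|_6$. In the remaining term, we use
\[
\frac{w_3^r}{r}=-\partial_z\psi,\qquad\psi=\frac1{r^2}\int_0^rw_3^z\,r'\dd r' .
\]
Hardy's inequality gives $\|\psi\|_6\le C\|w_3^z\|_6$. After an integration by parts in $z$, this term is bounded by $C\|g\|_3\|\partial_zg\|_2\|Y_3\|_6$. Sobolev's inequality for $Y_3$ now yields (3.8).
\end{proof}

\section{Dispersion of Kelvin waves}

In this section $\mu=M\mu_\alpha$ with $0\le\alpha<1/2$, and we study the linear equations
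\begin{equation*}
\partial_tw-\Delta w+K_\mu w+\nabla p=0,\qquad\D w=0. \tag{4.1}
\end{equation*}
We use the full weight $\sigma=\sqrt\rho$, which does not depend on $M$. By Lemma 3.1, and by letting $S\to\infty$ if $\alpha=0$, we have
\begin{equation*}
\|Y(t)\|_2^2+c_0\int_1^t\|DY\|_2^2\,\dd\tau\le\|Y(1)\|_2^2. \tag{4.2}
\end{equation*}
Fourier multipliers in $z$ commute with (4.1) and with $\sigma$. We shall prove the following.

\begin{lem}
Let $0<\lambda<\Lambda$. There is a function $\varepsilon(M)$, depending only on $\alpha,\lambda,\Lambda$ and tending to zero as $M\to\infty$, such that
\[
\int_1^\infty\|Y\|_3^2\,\dd t\le\varepsilon(M)\|Y(1)\|_2^2
\]
for all strong solutions of (4.1) with vertical spectrum in $\{\lambda\le|k|\le\Lambda\}$.
\end{lem}

\subsection{Normal modes}
We set
\[
n=\frac{\sqrt{2F\zeta}}{M}=\frac{2F}{M\sigma}=\frac{\sigma\zeta}{M}.
\]
This function is positive, independent of $M$, and smooth in $t$ with values in $L^\infty$. It satisfies $n\le C(t+r^2)^{\alpha-1}$ and $n(r,t)=t^{\alpha-1}n(r/\sqrt t,1)$.

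Let $H$ be the space of radial functions in $L^2(\R^2;\mathbb C)$. For $k>0$, let $\mathcal M_k$ be the space of fields $v=v^re_r+v^ze_z$ with $v^r,v^z\in H$ and $\D(v^re_r)+ikv^z=0$. In this section, $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^2)$.

\begin{prop}
For $k>0$ and $t\ge1$, there are numbers $\omega_j>0$ and orthonormal bases $\{\varphi_j\}$ of $H$ and $\{v_j\}$ of $\mathcal M_k$ such that
\begin{equation*}
nv_j^r=\omega_j\varphi_j,\qquad\langle nv^r,\varphi_j\rangle=\omega_j\langle v,v_j\rangle\quad\text{for }v\in\mathcal M_k. \tag{4.3}
\end{equation*}
The fields $v_j$ and $\sigma\varphi_je_\theta$ are $C^1$-functions of $(k,t)$ with values in $H^1(\R^2)$. For $t\ne t'$, the function
\begin{equation*}
k\longmapsto\int_{t'}^t\omega_j(k,\tau)\,\dd\tau \tag{4.4}
\end{equation*}
is real analytic and not affine on $(0,\infty)$.
\end{prop}

\begin{proof}
Let $\mathcal A=-\partial_r^2-r^{-1}\partial_r+r^{-2}$ be the operator $-\Delta$ acting on planar fields $ae_r$. We set
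\[
\mathcal T=k^2\,n\,(k^2+\mathcal A)^{-1}n .
\]
This operator is self-adjoint, positive and injective on $H$. It is compact because $n$ vanishes at infinity. Let $\omega_j^2$ be its eigenvalues in decreasing order, and let $\varphi_j$ be real normalized eigenfunctions. We define $v_j\in\mathcal M_k$ by
\[
v_j^r=\frac{k^2}{\omega_j}(k^2+\mathcal A)^{-1}(n\varphi_j),\qquad v_j^z=\frac ik d_j,\qquad d_j=\D(v_j^re_r).
\]
The first identity of (4.3) is clear. Since $(\mathcal Av_j^r)e_r=-\nabla d_j$, we have
\[
\omega_j^{-1}n\varphi_je_r-v_j=-k^{-2}(\nabla d_j+ikd_je_z).
\]
The right-hand side is orthogonal to $\mathcal M_k$, which gives the second identity. By (4.3), the $v_j$ are orthonormal. If $v\in\mathcal M_k$ is orthogonal to all of them, then $nv^r=0$ and hence $v=0$.

The function $a=v_j^r$ solves $(k^2+\mathcal A)a=k^2\omega_j^{-2}n^2a$. This ordinary differential equation has a regular singular point at $r=0$ with exponents $\pm1$. Its solutions which are square integrable near the origin of $\R^2$ thus form a one-dimensional space. Hence all eigenvalues are simple. By perturbation theory \cite[Chapter VII]{Kato}, $\omega_j$ and a suitable choice of $\varphi_j\in H$ are smooth in $(k,t)$ and analytic in $k$. It follows that $v_j^re_r$ is smooth in $(k,t)$ with values in $H^2(\R^2)$. Since $\sigma\varphi_j=2Fv_j^r/(M\omega_j)$, the asserted regularity follows.

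By scaling, $\omega_j(k,t)=t^{\alpha-1}\omega_j(k\sqrt t,1)$, so the function (4.4) is analytic. The inequalities $\mathcal A\ge0$ and $\mathcal A\ge r^{-2}$ imply
\[
0<\omega_j\le\min\{\|n\|_\infty,\ k\|rn\|_\infty\}.
\]
Thus (4.4) is bounded, does not vanish, and tends to zero as $k\to0$. It cannot be affine.
\end{proof}

\subsection{Decay along the axis}
We fix $I=[\lambda,\Lambda]$ and $T>1$.

\begin{prop}
Let $\beta$ be continuous on $I\times[1,T]$ and let $\Phi(k,t)=\pm\int_1^t\omega_j(k,\tau)\dd\tau$. Then, the norm of the operator
\[
(G_Mh)(z,t)=\int_Ie^{ikz+iM\Phi(k,t)}\beta(k,t)h(k)\,\dd k
\]
from $L^2(I)$ to $L^2(1,T;L^\infty(\R))$ tends to zero as $M\to\infty$.
\end{prop}

\begin{proof}
It suffices to estimate the operator $G:h\mapsto(G_Mh)(z(t),t)$ from $L^2(I)$ to $L^2(1,T)$, uniformly in measurable functions $z(t)$. The kernel of $GG^*$ is bounded in modulus by
\[
\kappa_M(t,t')=\sup_{z\in\R}\Big|\int_Ie^{ikz+iM\Psi(k)}\beta(k,t)\overline{\beta(k,t')}\,\dd k\Big|,
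\]
where $\Psi=\Phi(\cdot,t)-\Phi(\cdot,t')$. Hence $\|G\|^2\le\|\kappa_M\|_{L^2((1,T)^2)}$.

Let $t\ne t'$. By Proposition 4.2, $\Psi''$ has finitely many zeros in $I$. We approximate the amplitude in $L^1(I)$ by step functions vanishing near these zeros. On an interval where $|\Psi''|\ge c>0$, van der Corput's lemma \cite[Chapter VIII]{Stein} bounds the integral of $e^{ikz+iM\Psi}$ by $C(cM)^{-1/2}$, uniformly in $z$. Thus $\kappa_M(t,t')\to0$. Since $\kappa_M$ is uniformly bounded, the assertion follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma 4.1]
We may assume that $\|Y(1)\|_2=1$. Since $\|\nabla Y\|_2\ge\lambda\|Y\|_2$, (3.2) gives $\|Y(t)\|_2^2\le e^{-c_0\lambda^2(t-1)}$. By $\|Y\|_3^2\le C\|Y\|_2\|\nabla Y\|_2$ and (4.2), the integral of $\|Y\|_3^2$ over $(T,\infty)$ tends to zero as $T\to\infty$, uniformly in $M$. We may therefore restrict ourselves to a fixed interval $(1,T)$. By Lemma A.2 and (4.2), it is enough to show that
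\begin{equation*}
\int_1^T\sup_{z\in\R}|\langle Y(\cdot,z,t),\phi\rangle|^2\,\dd t\to0\qquad\text{as }M\to\infty, \tag{4.17}
\end{equation*}
uniformly in the data, for each fixed real axisymmetric field $\phi\in L^2(\R^2;\R^3)$.

Let $\hat Y=\hat v+\hat ge_\theta$ be the Fourier transform in $z$. As $Y$ is real, we only need to estimate $\int_Ie^{ikz}\langle\hat Y,\phi\rangle\dd k$. Since $\hat v(k,t)\in\mathcal M_k$, we can expand
\[
\langle\hat Y,\phi\rangle=\sum_j\Big(\langle\hat v,v_j\rangle\langle v_j,\phi\rangle+\langle\hat g,\varphi_j\rangle\langle\varphi_j,\phi^\theta\rangle\Big).
\]
By the Cauchy--Schwarz inequality and (4.2), the contribution of the terms with $j>j_0$ to (4.17) is at most
\[
C\int_1^T\!\!\int_I\sum_{j>j_0}\big(|\langle v_j,\phi\rangle|^2+|\langle\varphi_j,\phi^\theta\rangle|^2\big)\dd k\,\dd t .
\]
This quantity is independent of $M$ and tends to zero as $j_0\to\infty$. It remains to treat finitely many integrals of the form
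\begin{equation*}
\int_Ie^{ikz}\beta(k,t)c^\pm(k,t)\,\dd k,\qquad c^\pm=\langle\hat v,v_j\rangle\pm i\langle\hat g,\varphi_j\rangle, \tag{4.18}
\end{equation*}
where $\beta$ is continuous and independent of $M$.

We test the Fourier transform of (4.1) with $v_j$ and with $\sigma\varphi_je_\theta$. The pressure drops out. By (4.3), the term $K_\mu w$ contributes
\[
M\langle n\hat g,v_j^r\rangle=M\omega_j\langle\hat g,\varphi_j\rangle\qquad\text{and}\qquad-M\langle n\hat v^r,\varphi_j\rangle=-M\omega_j\langle\hat v,v_j\rangle
\]
to the time derivatives of $\langle\hat v,v_j\rangle$ and $\langle\hat g,\varphi_j\rangle$, respectively. Hence
\[
\partial_tc^\pm=\mp iM\omega_jc^\pm+h^\pm .
\]
Here $h^\pm$ consists of the viscous terms and of the terms with time derivatives of the two test fields. By Proposition 4.2, $|h^\pm|\le C\|\hat w(k,t)\|_{H^1(\R^2)}$ on $I\times[1,T]$. By (3.1) and (4.2), $h^\pm$ is bounded in $L^2(I\times(1,T))$, uniformly in $M$. With $\Phi=\mp\int_1^t\omega_j\,\dd\tau$, we have
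\[
c^\pm(k,t)=e^{iM\Phi(k,t)}\Big(c^\pm(k,1)+\int_1^te^{-iM\Phi(k,\tau)}h^\pm(k,\tau)\,\dd\tau\Big).
\]
By Minkowski's inequality, the norm of (4.18) in $L^2(1,T;L^\infty)$ is at most
\[
\|G_M\|\Big(\|c^\pm(\cdot,1)\|_{L^2(I)}+\int_1^T\|h^\pm(\cdot,\tau)\|_{L^2(I)}\dd\tau\Big)\le C\|G_M\| .
\]
Proposition 4.3 now gives (4.17).
\end{proof}

\section{Global bounds near a strong vortex}

Let $\mu=M\mu_\alpha$. We fix $S$ such that $(\mu,S)$ is admissible, and we use the bounded weight $\sigma$ of Section 3. For $\alpha=0$, we have $\rho(r,1)\le e^{r^2/4}$. After multiplying $R$ by a constant depending on $\alpha$, we may thus assume that the datum of Theorem 1.2 satisfies
\[
\|Y(1)\|_2^2+\|\partial_zY(1)\|_2^2\le R^2,
\]
both for this weight and for the full weight $\sqrt\rho$.

For $\Lambda\ge1$, let $P_\Lambda$ be the projection onto the vertical frequencies $|k|\le\Lambda$. Let $w_1$ be the solution of the linear equations (4.1) with $w_1(1)=P_\Lambda w_0$. Lemma 3.1, applied to $Jw_1$, and (A.2) give
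\begin{equation*}
\sup_{t\ge1}\|Y_1\|_X^2+\int_1^\infty\|DY_1\|_X^2\,\dd t\le CR^2,\qquad\int_1^\infty\|Y_1\|_Z^4\,\dd t\le CR^4. \tag{5.1}
\end{equation*}

\begin{prop}
For fixed $R$ and $\Lambda$, the quantity
\[
\mathcal I=\int_1^\infty\|Y_1\|_3^2\|\partial_zY_1\|_2^2\,\dd t
\]
tends to zero as $M\to\infty$, uniformly in $w_0$.
\end{prop}

\begin{proof}
Replacing $\sigma$ by $\sqrt\rho$ only increases $\mathcal I$, so we may work with the full weight. For $0<\lambda<1$, we split $Y_1=P_\lambda Y_1+(1-P_\lambda)Y_1$. We have $\|\partial_zY_1\|_2\le\min\{R,\|\nabla Y_1\|_2\}$. By (A.3) and (4.2),
\[
\int_1^\infty\|P_\lambda Y_1\|_3^2\|\partial_zY_1\|_2^2\,\dd t\le C\lambda^{\frac13}R^2\int_1^\infty\|\nabla Y_1\|_2^2\,\dd t\le C\lambda^{\frac13}R^4 .
\]
By Lemma 4.1, the other part contributes at most $C\varepsilon(M)R^4$. We let $M\to\infty$ and then $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
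Let $w$ be the maximal strong solution of (2.3) with $K=K_\mu$ and $f=0$, and let $w_2=w-w_1$. Then $\|Y_2(1)\|_X\le\Lambda^{-1/4}R$ and
\[
\partial_tw_2-\Delta w_2+K_\mu w_2+\nabla p=-w_1\cdot\nabla w_1-w_1\cdot\nabla w_2-w_2\cdot\nabla w_1-w_2\cdot\nabla w_2 .
\]
We apply Lemma 3.1 to $Jw_2$; this is justified by first truncating the vertical frequencies. The vertical spectrum of $w_1\cdot\nabla w_1$ lies in $\{|k|\le2\Lambda\}$. Hence (3.8) gives
\[
|B(w_1,w_1,J^2w_2)|=|B(w_1,w_1,P_{2\Lambda}J^2w_2)|\le C\Lambda\|Y_1\|_3\|\partial_zY_1\|_2\|DY_2\|_X .
\]
By (3.7) and (A.2), the other three terms are bounded by
\[
C\|Y_1\|_Z\|Y_2\|_X^{\frac12}\|DY_2\|_X^{\frac32}+C\|Y_2\|_X\|DY_2\|_X^2 .
\]
By Young's inequality, there is an absolute constant $c_1>0$ such that
\[
\frac{\dd}{\dd t}\|Y_2\|_X^2+\frac{c_0}{2}\|DY_2\|_X^2\le C\|Y_1\|_Z^4\|Y_2\|_X^2+C\Lambda^2\|Y_1\|_3^2\|\partial_zY_1\|_2^2
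\]
as long as $\|Y_2\|_X\le c_1$. On such an interval, (5.1) and Gronwall's inequality imply
\begin{equation*}
\|Y_2(t)\|_X^2+\int_1^t\|DY_2\|_X^2\,\dd\tau\le Ce^{CR^4}\big(\Lambda^{-\frac12}R^2+\Lambda^2\mathcal I\big). \tag{5.2}
\end{equation*}
We first choose $\Lambda$ and then, by Proposition 5.1, $M_0$, so that the right-hand side and $\Lambda^{-1/2}R^2$ are less than $\min\{c_1^2,R^2\}$ for $M\ge M_0$. By continuity, (5.2) holds on the whole interval of existence.

Together with (5.1), (3.1) and (A.2), this gives (1.3) and $\int\|w\|_Z^4\,\dd t\le CR^4$ on that interval. Finally, (2.5) and (2.6) yield
\begin{equation*}
\frac{\dd}{\dd t}\|\nabla w\|_2^2\le C\big(\|w\|_Z^4+M^2\big)\|\nabla w\|_2^2. \tag{5.3}
\end{equation*}
Thus $\|\nabla w\|_2$ is bounded on bounded time intervals, and $w$ is global by Lemma 2.1.
\end{proof}

\section{Solutions with finite energy}

\subsection{Cutting off the vortex}
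We now fix $\alpha=1/10$, and we let $M\ge1$ and $\mu=M\mu_\alpha$. For $1\le a\le b$ and $L\ge a$, let $\mu^a$ be the restriction of $\mu$ to $[0,a]$ and let $N=|\mu^a|=Ma^\alpha$. We set
\begin{gather*}
V(t)=V_{\mu^a}(t)-NV^0(t+b),\\
\chi(z,t)=\frac{L}{\sqrt{L^2+4(t-1)}}\exp\Big(-\frac{z^2}{L^2+4(t-1)}\Big),\qquad U=\chi V .
\end{gather*}
The field $U$ solves the heat equation. Its initial value is the Schwartz field
\begin{equation*}
W=\frac{e^{-z^2/L^2}}{r}\int_0^a\Big(e^{-r^2/4(1+b)}-e^{-r^2/4(1+s)}\Big)\dd\mu(s)\ e_\theta. \tag{6.1}
\end{equation*}
With $P=-\int_r^\infty(V^\theta)^2\dd r'/r'$, we have $U\cdot\nabla U=-\nabla(\chi^2P)+\partial_z(\chi^2)Pe_z$. Hence $u=U+w$ solves (1.1) if and only if $w$ solves (2.3) with
\[
Kw=\chi K_Vw+\partial_z\chi\,V^\theta w^ze_\theta,\qquad K_V=K_{\mu^a}(t)-NK^0(t+b),
\]
and $f=-\partial_z(\chi^2)Pe_z$.

Since $\|\partial_tV^0\|_{L^p(\R^2)}=C_pt^{-3/2+1/p}$, we have $\|V\|_{L^p(\R^2)}\le CNb\,t^{-3/2+1/p}$ for $p=4,\infty$. Hardy's inequality gives $\|P\|_{L^2(\R^2)}\le C\|V\|_{L^4(\R^2)}^2$. Moreover, $|\partial_z\chi|\le C/L$ and $\|\partial_z\chi\|_{L^2(\R)}\le CL^{-1/2}$. Given $a$ and $b$, we can therefore choose $L\ge a$ so large that
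\begin{equation*}
\|f(t)\|_2+\|K(t)-\chi K_V(t)\|_\infty\le N^{-1}t^{-\frac32}. \tag{6.2}
\end{equation*}
We always make this choice. From (2.4), (2.5) and $b\ge a$, we also obtain
\begin{gather*}
|K_V-K_\mu|\le CMa^{\alpha-1},\qquad|K_V-K_{\mu^a}|\le\frac{CN}{b},\qquad|K_V|\le\frac{CNb}{t^2}, \tag{6.3}\\
|K_Vw|\le CN(t)\,t^{-\frac12}|\nabla w|,\qquad N(t):=M\min\{t,a\}^\alpha. \tag{6.4}
\end{gather*}

\begin{lem}
For $M\ge1$ and $E\ge1$, there exist $T\ge1$ and $a_0\ge1$ with the following property. For every $a\ge a_0$ there is $b\ge a$ such that, for the above $K$ and $f$, a strong solution of (2.3) is global provided that
\begin{equation*}
\|w(\tau)\|_2^2+\tau\|\nabla w(\tau)\|_2^2\le E\qquad\text{for some }\tau\in[T,2T]. \tag{6.5}
\end{equation*}
\end{lem}

\begin{proof}
We set $t_1=a^{1-\alpha}$ and $t_2=b/N^2$, and we take $a$ and $b$ so large that $2T\le t_1\le t_2$. Let $\varepsilon_0>0$ be a small absolute constant. We first work on an interval starting at $\tau$ on which
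\begin{equation*}
\|w(t)\|_3\le\varepsilon_0,\qquad y(t):=\|\nabla w(t)\|_2^2\le t^{-\frac12}. \tag{6.6}
\end{equation*}

\noindent
\textit{Step 1. The energy.} On each of three time intervals we write $K=\chi K_\nu+K'$ and use the weight of the pair $(\nu,S)$ given below. The last column follows from (6.2) and (6.3).
\[
\begin{array}{c|c|c|c}
\text{interval}&\nu&S&S\int\|K'\|_\infty\dd t\\ \hline
[\tau,t_1]&\mu&\sqrt{10}&\le CM\\
{[t_1,t_2]}&\mu^a&1+2N/c_0&\le C\\
{[t_2,\infty)}&0&1&\le CN^3
\end{array}
\]
On the last interval $\sigma=1$, and (3.2) is a consequence of the usual energy identity. We apply (3.2) with $h=f-K'w-w\cdot\nabla w$. By (3.6) and (6.6), and since $f$ has no swirl,
\[
\frac{\dd}{\dd t}\|Y\|_2^2+\frac{c_0}{2}\|DY\|_2^2\le2S\|K'\|_\infty\|Y\|_2^2+2\|f\|_2\|Y\|_2 .
\]
We use Gronwall's inequality on each interval, and (3.1) at its end points. This gives
\begin{equation*}
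\|w(t)\|_2^2+\int_\tau^ty\,\dd s\le\mathcal E(t):=
\begin{cases}
E_1,&\tau\le t\le t_1,\\
CN^2E_1,&t_1<t\le t_2,\\
e^{CN^3}E_1,&t>t_2,
\end{cases} \tag{6.7}
\end{equation*}
where $E_1=Ce^{CM}E$ is independent of $T$, $a$ and $b$. We choose the constants so that $\mathcal E$ is non-decreasing and $\mathcal E\ge E$.

\noindent
\textit{Step 2. The gradient.} By (2.6), (6.2) and (6.4),
\[
y'\le Cy^3+CN(t)^2t^{-1}y+Ct^{-3}\mathcal E(t).
\]
Since $ty^2\le1$, we have $(ty)'\le CN(t)^2y+Ct^{-2}\mathcal E(t)$. We integrate and use (6.5) and (6.7) to obtain
\begin{equation*}
ty(t)\le CN(t)^2\mathcal E(t). \tag{6.8}
\end{equation*}

\noindent
\textit{Step 3. The parameters.} Let $\varepsilon>0$ be another small absolute constant. We arrange that
\begin{equation*}
N(t)^2\mathcal E(t)\le\varepsilon\sqrt t\qquad\text{for all }t\ge\tau. \tag{6.9}
\end{equation*}
On the three intervals, this follows from
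\[
M^2E_1\le\varepsilon T^{\frac3{10}},\qquad CM^4E_1a^{\frac25}\le\varepsilon a^{\frac9{20}},\qquad N^3e^{CN^3}E_1\le\varepsilon\sqrt b,
\]
respectively. These inequalities hold if we choose $T$, then $a_0$, and then $b$ sufficiently large.

By (6.7)--(6.9), we have $y\le C\varepsilon t^{-1/2}$ and $\|w\|_3^4\le C\mathcal Ey\le C\varepsilon^2$. For small $\varepsilon$, both inequalities of (6.6) are therefore strict. The same is true at $t=\tau$ by (6.5) and (6.9). By continuity, (6.6) persists as long as $w$ exists, and $w$ is global by Lemma 2.1.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem 1.1]
We take $R$ such that $\|w_0\|_2+\|\nabla w_0\|_2\le R$ for $w_0\in\mathcal K$, and we fix $M\ge\max\{1,M_0(\alpha,R)\}$. For $w_0\in\mathcal K$, let $\bar w$ be the global perturbation of $MV^\alpha$ given by Theorem 1.2. By (1.3), there is $E_0=CR^2$ such that for every $T\ge1$ we can find $\tau\in[T,2T]$, depending on $w_0$, with
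\[
\|\bar w(\tau)\|_2^2+\tau\|\nabla\bar w(\tau)\|_2^2\le E_0 .
\]
We take $T$ from Lemma 6.1 for $E=2E_0+2$. For $a\ge a_0$, we take $b$ from that lemma and $L$ as in (6.2).

By (1.3) and (5.3), the solutions $\bar w$ are bounded in $L^\infty(1,2T;H^1)$, uniformly in $w_0\in\mathcal K$. By Proposition 2.2 (i), they form a precompact subset of $C([1,2T];L^2)$. By (2.5), (6.2) and (6.3),
\[
|K-K_\mu|\le CM(1-\chi)+CMa^{\alpha-1}+N^{-1},\qquad0\le1-\chi\le\min\Big\{1,\frac{z^2+2t}{a^2}\Big\}.
\]
Thus $K-K_\mu$ is uniformly bounded and tends to zero pointwise as $a\to\infty$. Together with (6.2) and the precompactness, this shows that
\[
f+(K_\mu-K)\bar w\to0\quad\text{in }L^2(1,2T;L^2)\quad\text{as }a\to\infty,
\]
uniformly in $w_0\in\mathcal K$.

By Proposition 2.2 (ii), we can fix $a$ so that, for every $w_0\in\mathcal K$, the solution $w$ of (2.3) with $w(1)=w_0$ exists on $[1,2T]$ and satisfies $\|w-\bar w\|_{H^1}^2\le1/(2T)$ there. Then (6.5) holds, and $w$ is global by Lemma 6.1. Hence $u=U+w$ is a global strong solution of (1.1) with $u(1)=W+w_0$, where $W$ is the field (6.1).
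\end{proof}

\appendix

\section{Interpolation inequalities}

Here we collect the inequalities used in Sections 2, 4 and 5.

\begin{lem}
For a function $f$ on $\R^2$ with values in a Hilbert space, we have
\begin{equation*}
\|f\|_{L^p}\le C\|f\|_{L^2}^{2/p}\|\nabla f\|_{L^2}^{1-2/p},\qquad p=3,4. \tag{A.1}
\end{equation*}
For functions on $\R^3$, we have
\begin{align*}
\|f\|_Z^2&\le C\|f\|_X\|\nabla f\|_X, \tag{A.2}\\
\|P_\lambda f\|_3&\le C\lambda^{\frac16}\|f\|_2^{\frac23}\|\nabla f\|_2^{\frac13}. \tag{A.3}
\end{align*}
\end{lem}

\begin{proof}
We obtain (A.1) by applying the planar Gagliardo--Nirenberg inequality to the pointwise norm of $f$. The case of $H^{3/4}(\R)$ with $p=4$ is (A.2). For (A.3), we use Bernstein's inequality $\|P_\lambda f\|_{L^3(\R)}\le C\lambda^{1/6}\|f\|_{L^2(\R)}$ on each vertical line, and then (A.1) for $L^2(\R)$ with $p=3$.
\end{proof}

\begin{lem}
For $\Lambda,\delta>0$, there exist finitely many axisymmetric fields $\phi_i\in L^2(\R^2;\R^3)$ and a constant $C$ such that
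\[
\|f\|_3\le\delta\|f\|_{H^1}+C\|f\|_2^{\frac23}\sum_i\sup_{z\in\R}|\langle f(\cdot,z),\phi_i\rangle|^{\frac13}
\]
for all axisymmetric $f\in H^1(\R^3)$ with vertical spectrum in $\{|k|\le\Lambda\}$.
\end{lem}

\begin{proof}
An axisymmetric field $h\in H^1(\R^2;\R^3)$ has radial modulus, so $|h|\le Cr^{-1/2}\|h\|_{H^1}$ \cite{Strauss}. Hence these fields are compactly embedded in $L^3(\R^2)$. Let $\{\phi_i\}$ be an orthonormal basis of the axisymmetric fields in $L^2(\R^2;\R^3)$. For every $\delta'>0$ there is $i_0$ such that
\[
\|h\|_{L^3}\le\delta'\|h\|_{H^1}+i_0\sum_{i\le i_0}|\langle h,\phi_i\rangle| .
\]
Indeed, otherwise there would be a sequence of unit vectors in $H^1$ which converges weakly to zero and has $L^3$-norms above $\delta'$. We apply this inequality to $h=f(\cdot,z)$ and take the $L^3$-norm in $z$. By Bernstein's inequality, the first term is at most $C\delta'\Lambda^{1/6}\|f\|_{H^1}$. For the other terms, we interpolate between $L^2(\R)$ and $L^\infty(\R)$.
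\end{proof}

\end{document}
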